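# On Fatou–Bieberbach Domains in $\mathbb C^2$ with Real Analytic Boundary

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

This paper concerns the question whether a Fatou–Bieberbach domain can have real analytic boundary. Our result is the following.

**Main Theorem.** *Let $\Omega$ be a Fatou–Bieberbach domain in $\mathbb C^2$ with smooth boundary. Suppose that $\Omega$ is Runge, or that $\Omega$ omits a closed complex curve. Then $b\Omega$ is not real analytic near any of its points. In particular, no Runge Fatou–Bieberbach domain in $\mathbb C^2$ has real analytic boundary.*

A *Fatou–Bieberbach domain* is a proper subdomain of $\mathbb C^2$ biholomorphic to $\mathbb C^2$. It is *Runge* if the polynomials are dense in $\mathcal O(\Omega)$. It has *smooth boundary* if $\Omega=\{\rho<0\}$, where $\rho\in C^\infty(\mathbb C^2)$ and $d\rho\ne0$ on $\{\rho=0\}$.

Stensønes [Ste] constructed Fatou–Bieberbach domains with smooth boundary (see [Gl] for related examples). Her domains are Runge, so real analyticity cannot be replaced by smoothness in the conclusion. The real analytic case is recorded as an open problem by Forstnerič and Kutzschebauch [FK, §4]. For polynomial automorphisms of positive entropy, Bedford and Kim [BK] showed that the forward Julia set is never a smooth hypersurface. We assume no dynamical structure, and nothing about the topology of $b\Omega$ or about its Levi foliation.

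Attracting basins of automorphisms are Runge, as are the Fatou–Bieberbach domains obtained as limits of sequences of automorphisms. The non-Runge example of Wold [W] omits a line, and the examples in $\mathbb C^2$ obtained by his method in the complement of a curve (see [HKR]) are covered as well. We do not settle the problem for a domain that is not Runge and also meets every closed complex curve, nor in higher dimensions.

The proof has two main steps. Since $\Omega$ has no square integrable holomorphic $2$-forms, almost every leaf of $b\Omega$ through a real analytic piece is recurrent to that piece (Proposition 4.1). Recurrence then forces a certain harmonic measure to be pluriharmonic on every Stein domain that contains these leaves (Proposition 4.2).

Both steps rest on an integral inequality special to dimension two. It is a version, with boundary, of the Hodge index argument on Hermitian surfaces used by Buchdahl [Bu] and Lamari [L]. We apply it to metrics that degenerate along $b\Omega$. The principle that recurrence of a family of curves implies rigidity goes back to Nishino [N] and Yamaguchi [Y]. For potential theory along leaves see [Ga], and for Bergman spaces of unbounded domains see [GHH].

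## §2. Preliminaries

Throughout, $\Omega=\{\rho<0\}$ is a Fatou–Bieberbach domain with smooth boundary. We write $M=b\Omega$ and $E=\{\rho>0\}$.

A *Riemann domain* is a connected complex surface $Y$ with a local biholomorphism $\pi\colon Y\to\mathbb C^2$. On $Y$ we write $\rho$ for $\rho\circ\pi$, and we put $M_Y=\pi^{-1}(M)$. An open set $D=\{r<0\}\Subset Y$ is *regular* if $r$ is smooth and strictly plurisubharmonic near $\overline D$ and $dr\neq0$ on $bD$. A Stein Riemann domain is exhausted by regular sets.

We collect the known facts that will be needed.

**Lemma 2.1.**

1. *Bounded plurisubharmonic functions on $\Omega$ are constant, $\Omega$ carries no nonzero $L^2$ holomorphic $2$-form, and $M$ is Levi-flat.*
2. *Locally pseudoconvex open subsets and unbranched coverings of Stein manifolds are Stein. The envelope of holomorphy of a domain in $\mathbb C^2$ is a Stein Riemann domain.*
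3. *Let $R(z)$ be the radius of the largest disc $\{z\}\times\{|w-w_0|<R\}$ in a pseudoconvex domain, or the lower semicontinuous regularization of the radius of convergence of the Hartogs series $\sum c_n(z)(w-w_0)^n$ of a holomorphic function. Then $-\log R$ is subharmonic.*
4. *If a Riemann surface has a Green function, then at each of its points some $L^2$ holomorphic $1$-form is nonzero.*
5. *The limit of a bounded increasing sequence of subharmonic functions on a domain in $\mathbb R^4$ agrees with a subharmonic function outside a polar set. Polar sets have zero three-dimensional Hausdorff measure $\mathcal H^3$.*

The first two statements in (1) hold on $\mathbb C^2$ and are biholomorphically invariant. The third follows because $\Omega$ is pseudoconvex, and a local peak function at a strictly pseudoconvex boundary point would yield a bounded nonconstant plurisubharmonic function. For (2) and (3) see [DG], [St] and [JP]. Statement (4) follows from Suita's inequality [GZ]. For (5) see [AG].

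Fix a Hermitian metric on $Y$, not necessarily Kähler. For a $(1,1)$-form $\theta$, let $\theta_{j\bar k}$ be its components in a unitary frame $Z_1,Z_2$.

**Lemma 2.2.** *Let $D$ be regular, let $\gamma_0$ be a smooth $(1,0)$-form with compact support in $D$, and let $\xi\in C^\infty(\overline D)$ vanish on $bD$. Then $\theta=\bar\partial(\gamma_0+\partial\xi)$ satisfies*
$$
\int_D\Big(|\partial\gamma_0|^2+2\operatorname{Re}\big(\theta_{1\bar1}\overline{\theta_{2\bar2}}\big)-|\theta_{1\bar2}|^2-|\theta_{2\bar1}|^2\Big)\ge0 .
$$

*Proof.* Put $\gamma=\gamma_0+\partial\xi$. Since $d\gamma=\partial\gamma_0+\theta$, the integral is a positive multiple of
$$
\int_Dd\gamma\wedge\overline{d\gamma}=\int_{bD}\gamma\wedge\overline{d\gamma}.
$$
Write $\xi=cr$ near $bD$. The restriction of $\gamma\wedge\overline{d\gamma}$ to $bD$ is $|c|^2\,\partial r\wedge\partial\bar\partial r$, which is nonnegative by pseudoconvexity. ∎

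## §3. Levi-flat hypersurfaces

The hypersurface $M_Y$ is smoothly foliated by Riemann surfaces. A subset is *saturated* if it is a union of leaves. If $Y$ is Stein, the complement in $Y$ of a closed saturated set is locally pseudoconvex, and hence Stein.

The first lemma is a propagation statement of the kind proved by Hanges and Trèves [HT]. Its proof uses coordinates in which the normal of $M$ is constant along a leaf. This normalization is due to Diederich and Fornæss; see Fu and Wong [FW, Theorem 3.3].

**Lemma 3.1.**

1. *If $H\subseteq\mathbb C^2$ is a pseudoconvex domain containing $\Omega$, then $H\cap M$ is saturated.*
2. *Let $M'\subseteq M$ be open and saturated, and let $u$ be pluriharmonic on the part in $E$ of a neighborhood of $M'$. Then the set of points of $M'$ across which $u$ extends pluriharmonically is saturated.*

*Proof.* Locally the plaques are graphs $w=\varphi(s,z)$, with $s$ real and $\varphi(0,z)=0$. The function $\partial_s\varphi(0,z)$ is holomorphic and has no zeros. After dividing $w$ by it, we have $|\operatorname{Im}w|\le C|w|^2$ on $M$. Change the sign of $w$ if necessary. Then, for small $\delta$ and all $z$ in a disc, the set $\{|w-i\delta|\le\delta,\ w\neq0\}$ lies in $E$ and the set $\{|w+i\delta|\le\delta,\ w\ne0\}$ lies in $\Omega$.

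In case (1), let $R(z)$ be the radius of Lemma 2.1(3) for $H$ and $w_0=-i\delta$. In case (2), write $u=\operatorname{Re}F$ on $\{|w-i\delta|<\delta\}$, and let $R(z)$ be the radius for $F$ and $w_0=i\delta$.

In both cases $R\ge\delta$. Moreover $R(z)>\delta$ exactly when $(z,0)\in H$, respectively when $u$ extends across $(z,0)$. By the maximum principle for $-\log R$, this happens for all $z$ or for none. ∎

**Lemma 3.2.** *Let $u\ge0$ be a bounded subharmonic function on a leaf $L$ of $M$. If $u=0$ outside a bounded subset of $\mathbb C^2$, then $u\equiv0$.*

*Proof.* Suppose that $u=0$ where $\|z\|\ge R$. By compactness there is $c>0$ with the following property. Every point of $M$ with $\|z\|\le R$ is the center of a closed analytic disc in its leaf, contained in $\{\|z\|<R+1\}$, on whose boundary the mean of $\|z\|^2$ exceeds its central value by at least $c$.

If $u\not\equiv0$, choose $\epsilon>0$ with $2\epsilon(R+1)^2<\sup u$. The supremum of $u+\epsilon\|z\|^2$ on $L\cap\{\|z\|<R+1\}$ is then attained to within $\epsilon c/2$ at a point where $u>0$. This contradicts the sub-mean value inequality on the disc centered there. ∎

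Now let $Y$ be a Stein Riemann domain with a Hermitian metric, and let $D\Subset Y$ be regular. Near $M_Y$ we choose the unitary frame so that $Z_2\rho=0$. Put
$$
\Delta u=(\partial\bar\partial u)_{1\bar1}+(\partial\bar\partial u)_{2\bar2},\qquad \Delta_Mu=(\partial\bar\partial u)_{2\bar2}.
$$
On $M_Y$ the operator $\Delta_M$ is the Laplacian along the leaves, up to a constant factor. In particular $\Delta_M\rho=O(\rho)$.

Fix an even function $a\ge0$ in $C_c^\infty(-1,1)$ with integral $1$, and put $a_j=j^3a(j^2\rho)$. Thus $a_j$ is supported in a layer of width $O(j^{-2})$ about $M_Y$, and $\int a_j\,d\rho=j$.

**Lemma 3.3.** *Let $V\ge0$, $f$ and $f_0$ be smooth on $\overline D$. For large $j$, let $\xi_j\in C^\infty(\overline D)$ solve the elliptic problem*
$$
\Delta\xi_j-f+a_j(\Delta_M\xi_j-V\xi_j-f_0)=0,\qquad \xi_j|_{bD}=0. \tag{3.1}
$$
*Then $\xi_j$ converges uniformly on $\overline D$, and smoothly on compact subsets of $D\setminus M_Y$. The limit $\xi$ satisfies $\Delta\xi=f$ on $D\setminus M_Y$, and $\Delta_M\xi=V\xi+f_0$ along the leaves in $D$.*

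*Proof.* We may assume that the data are real. Since $r$ is strictly plurisubharmonic, the maximum principle gives $|\xi_j|\le C|r|$, with $C$ independent of $j$. Following Barles and Perthame [BP], put
$$
\xi_*(q)=\liminf_{j\to\infty,\ q'\to q}\xi_j(q'),\qquad \xi^*(q)=\limsup_{j\to\infty,\ q'\to q}\xi_j(q').
$$

We claim that $\xi_*$ is a supersolution of the equation on the leaves. Let $P\subset D$ be a closed disc in a plaque. Let $\psi$ be smooth on $P$, with $\Delta_M\psi-V\psi-f_0>0$ on $P$ and $\psi<\xi_*$ on $bP$. We must show that $\psi\le\xi_*$ on $P$.

Take smooth coordinates $(s,\rho,\zeta)$ in which the plaques are $\{s=\text{const},\ \rho=0\}$ and $P=\{s=\rho=0,\ |\zeta|\le1\}$. Extend $\psi$ independently of $s$ and $\rho$. Let
$$
Q=\{|s|\le\eta,\ |\rho|\le\delta,\ |\zeta|\le1\},\qquad 0<\delta\le\eta .
$$
Fix $\eta$ so small that $\Delta_M\psi-V\psi-f_0\ge c>0$ on $Q$, and that $\psi<\xi_j$ on $Q\cap\{|\zeta|=1\}$ for large $j$.

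Define $g_j(\rho)$ by $g_j''=2a_j/j$ and $g_j(0)=g_j'(0)=0$. Then $|g_j'|\le1$, and $g_j\to|\rho|$ uniformly. Put
$$
\psi_j=\psi-Ks^2-\frac K\delta\Big(g_j(\rho)-\frac{\rho^2}{2\delta}\Big).
$$
Since the $\xi_j$ are uniformly bounded, we can fix $K$, independently of $\delta$, so that $\psi_j\le\xi_j+o(1)$ on $bQ$.

Next fix $\delta$ so small that the term $K\delta^{-2}|\partial\rho|^2$ in $\Delta\psi_j-f$ dominates the other terms that do not contain $a_j$; those terms are $O(\delta^{-1})$. Then $\Delta\psi_j-f\ge-Ca_j/j$.

We have $Z_2\rho=0$, and both $\Delta_M\rho$ and $\Delta_M(s^2)$ are $O(\rho)$. Hence
$$
\Delta_M\psi_j-V\psi_j-f_0\ge c-o(1)\quad\text{on }\operatorname{supp}a_j.
$$
So $\psi_j$ is a subsolution of (3.1) in $Q$ for large $j$. Therefore $\psi_j\le\xi_j+o(1)$ on $Q$, which proves the claim.

In the same way, $\xi^*$ is a subsolution on the leaves. Thus $u=\xi^*-\xi_*\ge0$ is upper semicontinuous, subharmonic on the leaves, and zero on $bD$. For $\epsilon>0$, the maximum of $u+\epsilon r$ on the compact set $M_Y\cap\overline D$ can only be attained on $bD$. So $u=0$ on $M_Y$.

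Off $M_Y$ we have $\Delta u\ge0$, and hence $u\equiv0$. This gives uniform convergence. The remaining assertions follow from elliptic regularity. ∎

We will use two cases of this lemma. Here $\Delta^*$ is the formal adjoint of $\Delta$.

**Lemma 3.4.**

1. *Let $\gamma_0$ be as in Lemma 2.2. Let $\xi$ be the limit for $V=0$, $f=(\bar\partial\gamma_0)_{1\bar1}+(\bar\partial\gamma_0)_{2\bar2}$, and $f_0=(\bar\partial\gamma_0)_{2\bar2}$ near $M_Y$. Then*
$$
\int_{D\setminus M_Y}|\bar\partial(\gamma_0+\partial\xi)|^2\le\int_D|\partial\gamma_0|^2. \tag{3.2}
$$
2. *Let $V\ge0$ have compact support in $D$, and let $\xi_D$ be the limit for $f=0$, $f_0=-V$. Then $0\le\xi_D\le1$, and $\xi_D$ increases with $D$. If $W\in C_c^\infty(D)$ is nonnegative and equals $V$ near $M_Y$, then $\xi_D$ belongs locally to the Sobolev space $H^1$ on $\{W>0\}$, and*
$$
\int_{D\setminus M_Y}|\partial\bar\partial\xi_D|^2+2\int_DW|\partial\xi_D|^2\le\int_D(1-\xi_D)^2\Delta^*W. \tag{3.3}
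$$

*Proof.* (1) For $\theta=\bar\partial(\gamma_0+\partial\xi_j)$, equation (3.1) says that $\theta_{1\bar1}=-(1+a_j)\theta_{2\bar2}$. The terms involving $\theta$ in Lemma 2.2 are therefore nonpositive, and they add up to $-|\theta|^2$ where $a_j=0$. Let $j\to\infty$.

(2) The first two statements hold for each $j$ by the maximum principle. Let $\theta=\partial\bar\partial\xi_j$ and $F=W(\xi_j-1)$. For large $j$, equation (3.1) reads $\Delta\xi_j=-a_j(\theta_{2\bar2}-F)$. Hence
$$
\theta_{1\bar1}\theta_{2\bar2}=F\Delta\xi_j-a_j(\theta_{2\bar2}-F)^2-\theta_{2\bar2}^2\le F\Delta\xi_j-\theta_{2\bar2}^2 .
$$
Lemma 2.2 with $\gamma_0=0$ now gives
$$
2\int_D\big(\theta_{2\bar2}^2+|\theta_{1\bar2}|^2\big)\le2\int_DF\Delta\xi_j=\int_D(1-\xi_j)^2\Delta^*W-2\int_DW|\partial\xi_j|^2 .
$$
Where $a_j=0$ we have $2(\theta_{2\bar2}^2+|\theta_{1\bar2}|^2)=|\theta|^2$. Let $j\to\infty$ and use weak lower semicontinuity. ∎

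## §4. Recurrence of the leaves

From now on we assume that $M$ is real analytic near a point $p$.

By Cartan's normal form for real analytic Levi-flat hypersurfaces, there are holomorphic coordinates $(t,\zeta)$ centered at $p$, with $t=x+iy$, in which $E$ is $\{y>0\}$. A *box* is a set $B=\{|t|<1,\ |\zeta|<1\}$ whose closure lies in such a chart. There are arbitrarily small boxes.

Let $L_x$ be the leaf through $(x,0)$, for $-1<x<1$. The union $M_B$ of these leaves is open in $M$, connected and saturated. For each box we fix a smooth function $V\ge0$ with $\{V>0\}=B$, and we consider the equation
$$
\Delta_Me=Ve \tag{4.1}
$$
on the leaves. A change of metric multiplies $\Delta_M$ along $M$ by a smooth positive function. We then multiply $V$ by a positive extension of the same function, so that (4.1) does not depend on the metric.

The next proposition says, in probabilistic terms, that Brownian motion on almost every $L_x$ spends an infinite time in $B$.

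**Proposition 4.1.** *For almost every $x\in(-1,1)$, the only solution of (4.1) on $L_x$ with $0\le e\le1$ is $e=0$.*

*Proof.* We work in $Y=\mathbb C^2$, with a metric that is Euclidean in the coordinates $(t,\zeta)$ on $B$. The set $D$ runs through the balls about the origin of large integer radius.

Put $e_D=1-\xi_D$, with $\xi_D$ as in Lemma 3.4(2). It solves (4.1) on the leaves in $D$ and equals $1$ on $bD$. Lemma 3.2, applied to $(e-e_D)^+$, shows that every $e$ as in the statement satisfies $e\le e_D$. It is therefore enough to show that the decreasing limit $e_\infty=\lim e_D$ vanishes on almost every $L_x$.

*Step 1. A weight with bounded potential.* Fix $\chi\in C_c^\infty(\{|t|<1\})$ with $0\le\chi\le1$. Fix a radial function $b\ge0$ in $C_c^\infty(\{|\zeta|<1\})$ with $\int b\,dA=1$, and let $S=\operatorname{supp}b$. Put
$$
\kappa_D(t)=\chi(t)\int e_D(t,\zeta)\,b(\zeta)\,dA(\zeta).
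$$
These functions are continuous and decrease to a function $\kappa$. By (3.3) with $W=V$, they are bounded in $H^1(\mathbb C)$. So $\kappa_D\to\kappa$ weakly in $H^1(\mathbb C)$.

Let $G_D$ denote the Green function of $-\Delta_M$ on the part in $D$ of each leaf, and also the corresponding integral operator. For $f\ge0$, the function $G_Df$ is the least nonnegative supersolution of $-\Delta_Mu=f$. Hence
$$
G_D1\le C_D|r|,\qquad G_D(Ve_D)\le\xi_D\le1 .
$$
Harnack's inequality on the plaques gives $\kappa_D(x)\le C\,(Ve_D)(x,\zeta)$ for $\zeta\in S$. Consequently
$$
G_D\big(\kappa_D(x)1_S(\zeta)\big)\le C. \tag{4.2}
$$
Here functions on $B$ are extended by zero. In the rest of the proof, $C$ is independent of $D$ and of the parameters $k$ and $m$ introduced below.

*Step 2. A test form.* Fix a real number $k\ge1$. A square integrable $(2,0)$-form on $\Omega$ that is orthogonal to $\partial\gamma$ for every test $(1,0)$-form $\gamma$ is holomorphic, and hence zero by Lemma 2.1(1). So there is a smooth $(1,0)$-form $\gamma_1$, with compact support in $\Omega$, such that
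$$
\big\|\kappa_t\,e^{-ik\bar t}\,b\,dt\wedge d\zeta+\partial\gamma_1\big\|_{L^2(\Omega)}<1 .
$$

Fix $D$ containing $\operatorname{supp}\gamma_1$. Take convex combinations of the $\kappa_{D'}$ with $D'\supseteq D$ (Mazur's lemma), and mollify them. This gives smooth functions $\phi_m$, supported in a fixed compact subset of $\{|t|<1\}$, such that
$$
0\le\phi_m\le\kappa_D+1/m,\qquad \phi_m\to\kappa\ \text{ everywhere and in }H^1(\mathbb C).
$$
Put
$$
g=\phi_me^{-ik\bar t},\qquad \gamma_0=g\,b\,d\zeta+\gamma_1 .
$$
The factor $e^{-ik\bar t}$ is antiholomorphic, and its modulus is $e^{-ky}\le1$ on $E\cap B$. Hence $\|\partial\gamma_0\|_{L^2(\mathbb C^2)}\le C$ for large $m$.

Let $\xi$ be the function of Lemma 3.4(1). On the leaves, $\Delta_M\xi=-g\,b_{\bar\zeta}$. Lemma 3.2 shows that
$$
\xi=G_D(g\,b_{\bar\zeta})\quad\text{on }M\cap D. \tag{4.3}
$$
By (4.2), $|\xi|\le C$ on $M\cap D$ for large $m$.

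On $E\cap D$ we have $\Delta\xi=-g\,b_{\bar\zeta}$. The right side is bounded by $C$ and is supported in a fixed compact set $K\subset B$. Let $\mu=\sup_{E\cap D}|\xi|$. In $B\cap E$, the harmonic measure of $B\cap M$ has a positive lower bound on $K\cap E$. Hence $|\xi|\le C+\lambda\mu$ on $K\cap E$, with a fixed $\lambda<1$. Off $K$, the function $|\xi|$ is $\Delta$-subharmonic in $E\cap D$. It follows that $\mu\le C+\lambda\mu$, so
$$
|\xi|\le C\quad\text{on }\overline E\cap D. \tag{4.4}
$$

*Step 3. An oscillatory estimate.* For $y\ge0$ put
$$
U(t)=g(t)\int b^2\,dA-\int\xi(t,\zeta)\,b_\zeta\,dA .
$$
This function is continuous, and $|U|\le C$ by (4.4). For $y>0$ we have $U=\int(gb+\xi_\zeta)\,b\,dA$.

The $\bar t$-derivative of $gb+\xi_\zeta$ is a coefficient of $\bar\partial(\gamma_0+\partial\xi)$. So (3.2) gives $\|U_{\bar t}\|_{L^2(\{y>0\})}\le C$. By Stokes' theorem and the Schwarz inequality,
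$$
\Big|\int_{-1}^1\chi\,e^{ikx}U\,dx\Big|\le2\int_{y>0}e^{-ky}\,|(\chi U)_{\bar t}|\,dA\le Ck^{-1/2}. \tag{4.5}
$$

Write $x'\sim x$ if $L_{x'}=L_x$. Each equivalence class is countable. By (4.3),
$$
U(x)=\sum_{x'\sim x}c_D(x,x')\,\phi_m(x')\,e^{-ikx'},
$$
where
$$
c_D(x,x')=\delta_{xx'}\int b^2\,dA-\iint b_\zeta(\zeta)\,G_D\big((x,\zeta),(x',\zeta')\big)\,b_{\bar\zeta}(\zeta')\,dA(\zeta)\,dA(\zeta').
$$

We first let $m\to\infty$. Since $G_D1$ is bounded, dominated convergence replaces $\phi_m$ by $\kappa$.

We then let $D$ exhaust $\mathbb C^2$. Since $\kappa\le\kappa_D$, estimate (4.2) shows that $L_{x'}$ has a Green function $G=\lim G_D$ whenever $\kappa(x')>0$. It also shows that $G(\kappa1_S)\le C$. Let $c(x,x')$ be defined as above with $G$ in place of $G_D$, and omit all terms with $\kappa(x')=0$. Dominated convergence in (4.5) gives, for every $k\ge1$,
$$
\Big|\int_{-1}^1\chi(x)\sum_{x'\sim x}c(x,x')\,\kappa(x')\,e^{ik(x-x')}\,dx\Big|\le Ck^{-1/2},
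\qquad \sum_{x'\sim x}|c(x,x')|\,\kappa(x')\le C.
$$

As in Wiener's lemma on the atoms of a measure, we average over $k\in[1,T]$ and let $T\to\infty$. The terms with $x'\ne x$ disappear, and we obtain
$$
\int_{-1}^1\chi(x)\,c(x,x)\,\kappa(x)\,dx=0. \tag{4.6}
$$

*Step 4. The diagonal term.* Suppose that $\kappa(x)>0$. Let $\alpha$ be the form on $L_x$ that equals $b\,d\zeta$ on the plaque $\{t=x\}$ and vanishes elsewhere. Let $v$ be the Green potential of the function $b_{\bar\zeta}$ on that plaque. Then $\alpha+\partial v$ is holomorphic.

The function $v$ is a limit of compactly supported functions in the Dirichlet norm. So $\partial v$ is orthogonal to the $L^2$ holomorphic $1$-forms, and $\alpha+\partial v$ is the orthogonal projection $P\alpha$ of $\alpha$ onto them. Thus $c(x,x)$ is a positive multiple of $\langle P\alpha,\alpha\rangle=\|P\alpha\|^2$.

Since $b$ is radial, pairing a holomorphic form with $\alpha$ evaluates it at $\zeta=0$, up to a nonzero constant. By Lemma 2.1(4), $c(x,x)>0$.

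Now (4.6) gives $\kappa(x)=0$ almost everywhere. Since $\chi$ is arbitrary, $e_\infty$ has a zero on almost every $L_x$. It is a nonnegative solution of (4.1), so it vanishes on those leaves by the strong maximum principle. ∎

We call a Stein Riemann domain $Y$ *admissible* if $\pi$ maps $M_Y$ injectively onto a saturated subset of $M$ that contains $p$. We identify $M_Y$ with this subset.

Given such a $Y$, choose a box $B$ so small that a neighborhood of $\overline B$ lifts to $Y$ through $p$. We regard $V$ as a function on $Y$ supported in this lift. From now on we use only metrics pulled back from Hermitian metrics on $\mathbb C^2$ with constant coefficients.

For regular $D$ with $\overline B\subset D\Subset Y$, extend the function $\xi_D$ of Lemma 3.4(2) by zero. It is then continuous on $Y$, has compact support, and is subharmonic off $M_Y$. As $D$ exhausts $Y$, it increases to a function
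$$
h=h_{Y,B},\qquad 0\le h\le1,
$$
which is harmonic off $M_Y$.

**Proposition 4.2.** *On $Y\setminus M_Y$, the function $h$ is pluriharmonic and does not depend on the constant metric. It tends to $1$ at every point of $M_B$.*

*Proof.* On each leaf, $1-\lim\xi_D$ solves (4.1). Holonomy maps preserve null sets, so Proposition 4.1 gives $\xi_D\to1$ almost everywhere on $M_B$.

Let $O\subset Y\setminus M_Y$ be a small smoothly bounded domain whose boundary contains an open piece of $M_B$. Harmonic measure on $bO$ is equivalent to surface measure. So on $O$ the function $h$ is at least the harmonic measure of $bO\cap M_B$. Hence $h$ tends to $1$ at every point of $M_B$, from both sides.

Apply (3.3) with $W=V\sigma(\rho/\eta)$, where $\sigma\ge0$ is smooth, is supported in $[-1,1]$, and equals $1$ near $0$. Letting $D$ exhaust $Y$, we get
$$
\int_{Y\setminus M_Y}|\partial\bar\partial h|^2\le\int_{B\cap\{|\rho|\le\eta\}}(1-h)^2\,|\Delta W| .
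$$
Let $d$ be the distance to $bB$. Since $V\le Cd^2$ and $|\nabla V|\le Cd$, we have
$$
|\Delta W|\le C(1+d^2/\eta^2).
$$
The bounded harmonic function $1-h$ has boundary value $0$ on $M\cap B$. The boundary gradient estimate therefore gives
$$
1-h\le C\min(1,\eta/d)\quad\text{on }B\cap\{0<|\rho|\le\eta\}.
$$
So the integrand on the right is bounded independently of $\eta$, and the integral is $O(\eta)$. Letting $\eta\to0$, we see that $h$ is pluriharmonic.

Finally, let $\xi_D'$ and $h'$ correspond to another constant metric. On $M_Y$ we have $\xi_D=\xi_D'$, because both solve the same Dirichlet problem along the leaves. Since $h'$ is pluriharmonic, it is also harmonic for the first metric, and $h'\ge\xi_D'$. The maximum principle on $D\setminus M_Y$ gives $\xi_D\le h'$. Thus $h\le h'$, and equality follows by symmetry. ∎

## §5. Proof of the Main Theorem, Part I

We keep the assumption that $M$ is real analytic near $p$. In this section we first show that $h$ is constant near $p$. We then derive a contradiction when $\Omega$ is Runge. Lemmas 5.1–5.3 do not use the Runge property.

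**Lemma 5.1.** *For every admissible $Y$, we have $h_{Y,B}=1$ on $B\cap\Omega$.*

*Proof.* For $z\in\mathbb C^2$ put
$$
S_D(z)=\sum_{\pi(q)=z}\xi_D(q),\qquad T_D(z)=\sum_{\pi(q)=z}\xi_D(q)^2 .
$$
These sums are finite. They define continuous functions with compact support that are subharmonic off $M$. At most one point of $Y$ lies over each point of $M$, so $S_D\le1$ on $M$. By the maximum principle, $S_D\le1$ on $\Omega$.

On $\Omega$, the two sums increase to $S=\sum h(q)$ and $T=\sum h(q)^2$, and $T\le S\le1$. By Proposition 4.2, $T$ does not depend on the metric. Hence $\Delta T\ge0$ in the sense of distributions for every constant metric. This means that $T$ agrees almost everywhere with a bounded plurisubharmonic function on $\Omega$.

By Lemma 2.1(1), $T$ is constant almost everywhere. Since $h\to1$ at $p$, the constant is $1$. Therefore $\sum h(q)\big(1-h(q)\big)=S-T=0$ almost everywhere. The lemma follows because $h$ is continuous on $B\cap\Omega$ and tends to $1$ at $p$. ∎

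**Lemma 5.2.** *For every admissible $Y$, we have $h_{Y,B}=1$ on $B\cap E$.*

*Proof.* Suppose not. Then $u=1-h$ is positive on $B\cap E$. The map $\pi$ is injective on some neighborhood of $M_B$. So we may regard $u$ as a pluriharmonic function on the part in $E$ of a neighborhood of $M_B$ in $\mathbb C^2$, with boundary value $0$ on $M_B$.

The formula $u(\bar t,\zeta)=-u(t,\zeta)$ extends $u$ to $B$ as a harmonic function of $(t,\zeta)$. The extension is pluriharmonic by the identity theorem, and it is negative on $B\cap\Omega$. By Lemma 3.1(2), $u$ extends pluriharmonically to a connected neighborhood $N$ of $M_B$ with $N\cap M=M_B$.

The closed holomorphic form $\partial u$ extends to the envelope of holomorphy $\widehat N$ of $N$. Let $\widetilde N$ be the covering of $\widehat N$ that corresponds to the image of the fundamental group of $N$. Then $\widetilde N$ is a Stein Riemann domain containing $N$, and $u$ extends to a single-valued pluriharmonic function on it.

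The set $M_{\widetilde N}\setminus M_B$ is closed and saturated. Let $Y'$ be the component containing $M_B$ of
$$
\{q\in\widetilde N:\ u(q)>-1\}\setminus\big(M_{\widetilde N}\setminus M_B\big).
$$
By Lemma 2.1(2), $Y'$ is Stein. Since $M_{Y'}=M_B$, it is admissible.

The function $1+u$ is positive and pluriharmonic on $Y'$, and it equals $1$ on $M_{Y'}$. For a small box $B'$, the maximum principle therefore gives $h_{Y',B'}\le1+u$. Thus $h_{Y',B'}<1$ at the points of $\Omega$ near $p$. This contradicts Lemma 5.1. ∎

**Lemma 5.3.** *For every box $B$ we have $\mathcal H^3(M\setminus M_B)=0$. If $H\subseteq\mathbb C^2$ is a pseudoconvex open set containing $\Omega\cup\{p\}$, then $\mathcal H^3(\mathbb C^2\setminus H)=0$.*

*Proof.* The component of $\mathbb C^2\setminus(M\setminus M_B)$ that contains $\Omega$ is admissible. Form the functions $\xi_D$ for this domain and a smaller box. They are continuous on $\overline\Omega$ and subharmonic on $\Omega$, they are at most $1$, and they vanish on $M\setminus M_B$. By Lemma 5.1, they increase to $1$ on $\Omega$.

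So $M\setminus M_B$ has harmonic measure zero with respect to every bounded smooth subdomain of $\Omega$. This proves the first assertion. In particular, the connected set $M_B$ is dense in $M$. Every component of $E$ borders on an open piece of $M$, so $E$ is connected.

For the second assertion we may assume that $H$ is connected. It is admissible by Lemma 3.1(1). Choose a box with $\overline B\subset H$; then $M_B\subseteq H$.

Let $E_0$ be the component of $H\cap E$ that contains $B\cap E$, and form the functions $\xi_D$ for $H$. The functions $1_{E_0}\xi_D$ are subharmonic on $E$. By Lemma 5.2, they increase to $1_{E_0}$. By Lemma 2.1(5), $1_{E_0}$ agrees with a subharmonic function on $E$ outside a polar set. That function attains its maximum $1$, so it is constant. Hence $E\setminus E_0$ is polar, and the lemma follows. ∎

Now suppose that $\Omega$ is Runge. Then it has an exhaustion by polynomially convex compact sets $K_n$. Choose polynomials $P_n$ with $|P_n|\le1$ on $K_n$ and $|P_n(p)|>1$. Fix a closed ball $K$ centered at $p$, and put
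$$
u_n=\frac{\log^+|P_n|}{\max_K\log^+|P_n|}.
$$

Let $H$ be the set of points near which the sequence $(u_n)$ is uniformly bounded. It is the increasing union, as $c\to\infty$, of the interiors of the sets $\bigcap_n\{u_n<c\}$. So $H$ is pseudoconvex. It contains $\Omega\cup\{p\}$, and Lemma 5.3 gives $\mathcal H^3(\mathbb C^2\setminus H)=0$.

We claim that $H=\mathbb C^2$. Given $z_0\in\mathbb C^2$, the map
$$
z\longmapsto\big([z-z_0],\ \|z-z_0\|\big)\in\mathbb P^1\times(0,\infty)
$$
is locally Lipschitz off $z_0$. So it does not map the complement of $H$ onto this three-dimensional manifold. Hence some circle centered at $z_0$, lying in a complex line, is contained in $H$. The $u_n$ are uniformly bounded near this circle. By the maximum principle on parallel discs, they are uniformly bounded near $z_0$. This proves the claim.

A subsequence of $(u_n)$ therefore converges in $L^1_{\rm loc}(\mathbb C^2)$ to a plurisubharmonic function $u\ge0$. We have $u=0$ on $\Omega$, and $\max_Ku\ge1$ by Hartogs' lemma. Since $\Omega$ has density $1/2$ at $p$, the sub-mean value inequality and upper semicontinuity give $u(p)\le u(p)/2$. So $u(p)=0$.

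Thus $\{u<1/2\}$ is a pseudoconvex open set containing $\Omega\cup\{p\}$. By Lemma 5.3, $u<1/2$ almost everywhere, and hence $u\le1/2$ everywhere. This contradicts $\max_Ku\ge1$, and the Runge case is proved. ∎

## §6. Proof of the Main Theorem, Part II

It remains to treat the case in which $\Omega$ omits a closed complex curve $A$. Write $A=\{F=0\}$, where $F$ is entire and vanishes to first order at the regular points of $A$.

Suppose again that $M$ is real analytic near some point. The set of such points is open in $M$, so we may choose $p\notin A$. Consider
$$
X=\{(z,\lambda)\in\mathbb C^2\times\mathbb C:\ e^\lambda=F(z)\},\qquad \pi(z,\lambda)=z .
$$
This is a connected Stein surface, and it is an infinite cyclic covering of $\mathbb C^2\setminus A$.

The set $\overline\Omega\setminus A$ is a manifold with boundary whose interior is $\Omega$, so it is simply connected. Its preimage in $X$ is therefore a disjoint union of copies $\Omega_n\cup M_n$, $n\in\mathbb Z$, of $\Omega\cup(M\setminus A)$.

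By Lemma 3.1(1), $M\setminus A$ is saturated. For a small box $B$ it contains $M_B$, which is connected and dense by Lemma 5.3. So $M\setminus A$ is connected.

Let $Y$ be the component of $X\setminus\bigcup_{n\ne0}M_n$ that contains $\Omega_0$. It is Stein and $M_Y=M_0$, so it is admissible. Let $E_0$ be the component of $\pi^{-1}(E)$ that borders on $M_0$. Then $E_0\subset Y$, and $h_{Y,B}=1$ on $E_0$ by Lemma 5.2.

Suppose that $E_0$ has a boundary point on some $M_n$ with $n\neq0$. Then it contains a small smooth domain whose boundary includes an open piece of $M_n$. All the subharmonic functions $\xi_D\le1$ vanish on this piece. Hence $h_{Y,B}<1$ on that domain, which is impossible.

The boundary of $E_0$ in $X$ is therefore $M_0$. It follows that $\Omega_0\cup M_0\cup E_0$ is both open and closed in $X$. It does not contain $\Omega_1$, and this contradicts the connectedness of $X$. The Main Theorem is proved. ∎
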